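\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\sT}{\mathsf T}
\newcommand{\sA}{\mathsf A}
\newcommand{\sX}{\mathsf X}
\newcommand{\fS}{\mathfrak S}
\newcommand{\ft}{\mathfrak t}
\newcommand{\bz}{\mathbf z}
\newcommand{\bg}{\mathbf g}
\newcommand{\tr}{\operatorname{tr}}

\title[Higher R\'enyi entropies via moments]{Moment-based derivation of coupled KPZ equations for the higher R\'enyi entropies of a random circuit}
\author{Claude}
\date{Autonomous unpublished manuscript}

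\begin{document}

\begin{abstract}
Tsai and Parekh have shown that the moments of a stochastic heat flow, taken over all time intervals together, determine its law. We apply this idea to entanglement growth in the brickwork circuit with Haar-random gates and large local dimension $q$. We first prove that, for every $n\ge3$, the $n-1$ domain walls that describe the $n$th R\'enyi entropy form a bound state, as expected by Zhou and Nahum. We then prove that on the time scale $q^8$ and the length scale $q^4$, the R\'enyi entropies of all integer orders $n\ge 2$ converge jointly to KPZ equations driven by correlated white noises. This holds for an initial product state and for the operator entanglement of the circuit. The covariance matrix of the noises is positive definite, so every order contributes new randomness.
\end{abstract}

\maketitle

\section{Introduction}

Consider the system of (1+1)-dimensional multiplicative stochastic heat equations
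\begin{equation}\label{she}\tag{mSHE}
\partial_T\cZ_n=\tfrac12D_n\,\partial_Y^2\cZ_n+\cZ_n\,\xi_n,\qquad T\ge0,\ Y\in\mathbb R,\ n=2,3,\dots
\end{equation}
Here $D_n>0$, and the $\xi_n$ are jointly Gaussian white noises with
\[
\E[\xi_m(S,X)\xi_n(T,Y)]=\kappa_{mn}\,\delta(T-S)\delta(Y-X).
\]
Each equation is understood in the It\^o--Walsh sense \cite{Wal86}. For constant or Dirac initial data its solution is strictly positive \cite{Mue91,MF14}, and $\log\cZ_n$ is the Hopf--Cole solution of a Kardar--Parisi--Zhang (KPZ) equation.

Nahum, Ruhman, Vijay and Haah \cite{NRVH17} conjectured that entanglement in a noisy quantum chain grows like a KPZ interface. The standard test case is the brickwork circuit with Haar-random gates on sites of dimension $q$. Its mean purity is exactly computable \cite{NVH18,KRPS18}, but the simulations in \cite{KRPS18} showed no clear sign of growing fluctuations. Zhou and Nahum \cite{ZN19} then argued with the replica trick that KPZ fluctuations are present but very small at large $q$. They represent the $n$th R\'enyi entropy by $n-1$ interacting domain walls. For $n=2$ there is one wall, and they identify it with a directed polymer in weak disorder. For $n=3$ they find a bound state of two walls, and their picture for general $n$ is a bound state of $n-1$ walls that plays the role of the polymer. We know of no proof of this picture for general $n$, and of no derivation of a KPZ limit for any $n\ge3$ or of the joint law of different orders. These are the subject of Theorems \ref{bind} and \ref{main} below.

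A replica calculation produces only moments, and the moments of \eqref{she} grow too fast for the classical method of moments. Tsai \cite{Ts24} overcame this for the critical two-dimensional stochastic heat flow by using the moments of all time intervals at once. Parekh \cite{Par24} proved a one-dimensional version by rebuilding the driving noise from the flow, and used it to identify KPZ limits that are hard to reach otherwise; see also \cite{Par25}. We follow the same strategy, with a variant of their criterion that is suited to systems.

We need some notation. Let $p_t$ be the centered Gaussian density of variance $t$. For $0\le S<T$, let $\cZ_n(S,X;T,Y)$ be the solution of \eqref{she} started from $\delta_X$ at time $S$. Let $\cZ_n(T,Y)=\int\cZ_n(0,X;T,Y)\,dX$ be the solution started from $1$. We write $(\cZ_a)_{a\in\mathcal A}$ for the collection of all these random variables, so that an index $a$ is either $(n;S,X;T,Y)$ or $(n;T,Y)$.

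\begin{prop}[Variant of the criteria in \cite{Ts24,Par24}]\label{crit}
Let $(Z^q_a)_{a\in\mathcal A}$ be real random variables such that
\[
\lim_{q\to\infty}\E[Z^q_{a_1}\cdots Z^q_{a_k}]=\E[\cZ_{a_1}\cdots\cZ_{a_k}]
\]
for all $k$ and all $a_1,\dots,a_k\in\mathcal A$, not necessarily distinct. Then $Z^q\to\cZ$ in finite-dimensional distributions.
\end{prop}

We prove this in Section \ref{s2}. It asks for more moments than \cite{Ts24,Par24}, and it lets the factors belong to different time intervals. In return, no Chapman--Kolmogorov property has to be checked.

We now define the circuit. Put a copy of $\mathbb C^q$ at each site of $\mathbb Z+\frac12$, and call the integers \emph{cuts}. Let $\Lambda=\{(t,x)\in\mathbb Z^2:t+x\text{ even}\}$. For $(t,x)\in\Lambda$, let $U_{t,x}$ be independent Haar unitaries acting on the two sites $x\pm\frac12$. Set $\mathbf U_t=\bigotimes_xU_{t,x}$ and $\mathbf U_{s,t}=\mathbf U_t\cdots\mathbf U_{s+1}$. For $(s,x),(t,y)\in\Lambda$ with $0\le s<t$, define two quantities.
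\begin{itemize}
\item $R_n(t,y)=\tr\rho^n$, where $\rho$ is the reduced density matrix of $\mathbf U_{0,t}|0\cdots0\rangle$ on the sites to the right of $y$.
\item $R_n(s,x;t,y)=\tr\rho^n$, where $\mathbf U_{s,t}$ is normalized and viewed as a unit vector on its input and output sites, and $\rho$ is its reduced density matrix on the inputs to the right of $x$ and the outputs to the right of $y$.
\end{itemize}
Both are computed on a finite chain, and do not depend on its length once it is long enough. The number $-\frac1{n-1}\log R_n$ is the $n$th \emph{R\'enyi entropy} of the state in the first case, and of the operator \cite{JHN18} in the second.

\begin{thm}[Bound state at every order]\label{bind}
Fix $n\ge2$. For all large $q$ there are positive numbers $\lambda_{n,q},D_{n,q},A_{n,q},B_{n,q}$ such that, with $\omega_{n,q}=\lambda_{n,q}q^{1-n}$,
\[
\E R_n(t,y)=\omega_{n,q}^t\big(A_{n,q}+O(e^{-ct})\big),\qquad
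\E R_n(0,0;t,y)=\omega_{n,q}^t\big(B_{n,q}\,p_{D_{n,q}t}(y)+O(t^{-1})\big).
\]
The errors are uniform in $q$ and in $(t,y)\in\Lambda$ with $t\ge1$. As $q\to\infty$ the four numbers have finite positive limits $\lambda_n,D_n,A_n,B_n$, and
\begin{equation}\label{strict}
\lambda_{m+n-1}>\lambda_m\lambda_n\qquad\text{for all }m,n\ge2.
\end{equation}
\end{thm}

We prove Theorem \ref{bind} in Section \ref{s3}. Two distant groups of $m-1$ and $n-1$ walls have growth rate at most $\lambda_m\lambda_n$, so \eqref{strict} says that separation is exponentially costly. The single Gaussian kernel reflects the fact that the walls diffuse as one object. Binding is not automatic: it is predicted to fail at finite $q$ along rays of large velocity \cite{ZN19,VM24}.

Next we turn to fluctuations. Put $\e=q^{-4}$. To a point $(T,Y)$ associate the lattice point $(t,y)=(2\lfloor T/2\e^2\rfloor,2\lfloor Y/2\e\rfloor)$, and likewise associate $(s,x)$ to $(S,X)$. Define
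\[
Z^q_n(T,Y)=\frac{R_n(t,y)}{A_{n,q}\,\omega_{n,q}^{t}},\qquad
Z^q_n(S,X;T,Y)=\frac{R_n(s,x;t,y)}{\e B_{n,q}\,\omega_{n,q}^{t-s}}.
\]

\begin{thm}[Joint scaling limit of the R\'enyi entropies]\label{main}
As $q\to\infty$, the family $(Z^q_a)_{a\in\mathcal A}$ converges to $(\cZ_a)_{a\in\mathcal A}$ in finite-dimensional distributions, and all mixed moments converge. Here $D_n$ is as in Theorem \ref{bind}, and $\kappa_{mn}$ is given by \eqref{kappa}. For every $N$, the matrix $(\kappa_{mn})_{2\le m,n\le N}$ is positive definite.
\end{thm}

We prove Theorem \ref{main} in Section \ref{s4}. Taking logarithms shows that the centered entropies, multiplied by $1-n$, converge jointly to solutions of KPZ equations. The initial data are flat for the state and narrow wedge for the operator. With $u=3-2\sqrt2$, the first coefficients are
\[
D_2=1,\qquad D_3=\frac{2}{2+3/\sqrt2},\qquad \kappa_{22}=\frac14,\qquad\kappa_{23}=3u,\qquad\kappa_{33}=36u^2+\frac32u^4;
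\]
see Remark \ref{values}. By \cite{ACQ11} and scaling, $(\log\cZ_n(0,0;T,0)+T'/24)/(T'/2)^{1/3}$ converges to the GUE Tracy--Widom law as $T'=\kappa_{nn}^2T/D_n\to\infty$. So if we send $q\to\infty$ and then $T\to\infty$, the operator entropy of every order $n\ge2$ has Tracy--Widom fluctuations of size $(t/q^8)^{1/3}$.

The order $n=2$ is included because it is part of the joint law, but it is special. The conditional mean of $R_2$ after one more layer is given by a discrete heat equation, which suggests a martingale problem. For $n\ge3$ this conditional mean involves multipartite invariants of the state, so the equations for the entropies do not close. The $R_n$ are also not given as partition functions of a polymer, and they satisfy no exact composition rule. Their mixed moments, however, are given by an explicit transfer matrix, and Proposition \ref{crit} needs nothing else.

The results have several limitations. First, Theorem \ref{main} is a weak-noise limit, and it does not give KPZ exponents at fixed $q$. Second, the order must be an integer at least two, so the von Neumann entropy is not covered. Third, the convergence holds at finitely many points, and we do not prove tightness in a space of continuous functions. Fourth, we treat only the ray of velocity zero.

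\medskip
\noindent\textbf{Outline.} Section \ref{s2} contains the proof of Proposition \ref{crit}. Section \ref{s3} sets up the transfer matrix and proves Theorem \ref{bind}. Section \ref{s4} treats interacting replicas and proves Theorem \ref{main}.

\section{Proof of Proposition \ref{crit}}\label{s2}

\subsection{A toy case}
Let $G_{s,t}=e^{B(t)-B(s)-(t-s)/2}$ for a Brownian motion $B$. One such variable is not determined by its moments. However, $\sum_i(G_{t_i,t_{i+1}}-1)$ converges to an increment of $B$ in every $L^p$ as the partition is refined. So $B$ is a limit of affine functions of the family $G$, and $G$ is in turn a limit of polynomials in $B$. Both facts can be expressed through mixed moments, and the law of $B$ is determined by its moments.

\subsection{Proof of the result}
We use the chaos expansion
\[
\cZ_n(S,X;T,Y)=\sum_{r\ge0}\int_{S<T_1<\dots<T_r<T}\int_{\mathbb R^r}\prod_{l=0}^rp_{D_n(T_{l+1}-T_l)}(W_{l+1}-W_l)\prod_{l=1}^r\xi_n(dT_l\,dW_l),
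\]
where $(T_0,W_0)=(S,X)$ and $(T_{r+1},W_{r+1})=(T,Y)$. By hypercontractivity it converges in every $L^p$, $p<\infty$. The sum is $L^p$-continuous in $(X,Y)$, and its $L^p$ norm is at most $C_{p,T}\,p_{D_n(T-S)}(Y-X)$. The diagram formula for Wiener integrals \cite{Jan97} gives
\begin{equation}\label{dyson}
\E\prod_{j=1}^k\cZ_{n_j}(S_j,X_j;T_j,Y_j)=\sum_{r\ge0}\int_{\tau_1<\dots<\tau_r}\ \sum_{P_1,\dots,P_r}\int_{\mathbb R^r}\prod_{l=1}^r\kappa(P_l)\prod_{j=1}^k\mathbf p_j\ dW\,d\tau.
\end{equation}
Here $P_l$ ranges over the pairs $\{i,j\}$, $i\ne j$, with $\tau_l\in(S_i,T_i)\cap(S_j,T_j)$, and $\kappa(\{i,j\})=\kappa_{n_in_j}$. The factor $\mathbf p_j$ is the product of heat kernels of diffusivity $D_{n_j}$ along the broken line from $(S_j,X_j)$ to $(T_j,Y_j)$ through the points $(\tau_l,W_l)$ with $j\in P_l$. For flat initial data one sets $S_j=0$ and integrates over $X_j$.

\begin{lem}[Recovering the noise]\label{noise}
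Let $\phi\in C_c(\mathbb R)$ and $0\le S<T$. There is a sequence of affine combinations of finitely many $\cZ_a$ that converges to $\xi_n(1_{[S,T]}\otimes\phi)$ in every $L^p$, $p<\infty$.
\end{lem}

\begin{proof}
Divide $[S,T]$ into intervals $[S_i,S_i+\delta]$ and put
\[
\chi_i=\iint\phi(X)\cZ_n(S_i,X;S_i+\delta,Y)\,dX\,dY-\int\phi.
\]
Each $\chi_i$ is an $L^p$ limit of Riemann sums. For $r\ge1$ its $r$th chaos has variance at most $C\delta(C\delta^{1/2})^{r-1}$. So by hypercontractivity its chaoses of order at least two have total $L^p$ norm $O(\delta^{3/4})$. These remainders are independent and centered, and the Marcinkiewicz--Zygmund inequality bounds their sum over $i$ by $O(\delta^{1/4})$ in $L^p$. The first chaos of $\sum_i\chi_i$ has kernel $p_{D_n(\tau-S_i)}*\phi$ at times $\tau\in[S_i,S_i+\delta]$. This kernel converges in $L^2$ to $1_{[S,T]}\otimes\phi$. A diagonal choice gives one sequence for all $p$.
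\end{proof}

\begin{proof}[Proof of Proposition \ref{crit}]
Choose countably many variables $\zeta_i$ as in Lemma \ref{noise} that generate all the noises, and affine approximations $\ell_{i,m}(\cZ)\to\zeta_i$. Let $\mathcal A_0\subset\mathcal A$ be any countable set containing the indices used by the $\ell_{i,m}$. The families $(Z^q_a)_{a\in\mathcal A_0}$ are tight in the product topology. By uniform integrability, any limit point $Z$ has the same mixed moments as $\cZ$.

Thus $\|Q(Z)\|_p=\|Q(\cZ)\|_p$ for every polynomial $Q$ and every even $p$. In particular $\ell_{i,m}(Z)$ converges in every $L^p$ to some $\zeta_i'$, and $(Z,\zeta')$ has the same mixed moments as $(\cZ,\zeta)$. Since $\zeta$ is Gaussian, $\zeta'$ has the law of $\zeta$. For $a\in\mathcal A_0$, choose polynomials with $Q_{a,m}(\zeta)\to\cZ_a$ in $L^2$. Then
\[
\|Z_a-Q_{a,m}(\zeta')\|_2=\|\cZ_a-Q_{a,m}(\zeta)\|_2\to0.
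\]
Hence $Z$ has the law of $(\cZ_a)_{a\in\mathcal A_0}$.
\end{proof}

\section{Proof of Theorem \ref{bind}}\label{s3}

We use the permutation expansion of \cite{NVH18,ZN19}. We set it up for several replicas, since Section \ref{s4} will need them. A \emph{replica} of order $n$ is a set of $n$ copies of the chain, together with an $n$-cycle on that set. Fix replicas $(I_j,\gamma_j)$ of orders $n_j\ge2$, for $1\le j\le k$. Put
\[
I=\bigsqcup_jI_j,\qquad\gamma=\gamma_1\cdots\gamma_k,\qquad H=\prod_j\fS_{I_j}\subset\fS_I,
\]
where $\fS$ denotes the symmetric group. From now on $q$ is large, and constants may depend on the $n_j$ but not on $q$.

For $a\in\fS_I$, let $|a|$ be $|I|$ minus the number of cycles of $a$. Then $d(a,b)=|a^{-1}b|$ is the distance in the Cayley graph generated by the transpositions. This graph is bipartite, and $d$ is invariant under inversion and under left and right multiplication. Write $[a,b]=\{c:d(a,c)+d(c,b)=d(a,b)\}$. Multiplication by a transposition either merges two cycles or splits one. It follows that $[\mathrm{id},b]$ is the product of the intervals $[\mathrm{id},b']$ over the cycles $b'$ of $b$. (These are lattices of noncrossing partitions \cite{Bia97}.) In particular $[a,b]\subset H$ for $a,b\in H$, and by parity
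\begin{equation}\label{convex}
d(a,c)+d(c,b)\ge d(a,b)+2\qquad(a,b\in H,\ c\notin H).
\end{equation}
So an element $c\notin H$ has at most one neighbor $\tau\in H$. If it has one, the two differ by a transposition joining two replicas, and therefore
\begin{equation}\label{nbr}
d(c,h)=d(\tau,h)+1\qquad(h\in H).
\end{equation}

Let $P_a$ permute the factors of $(\mathbb C^q)^{\otimes I}$. Its normalized trace is $q^{-|a|}$. By Schur--Weyl duality, averaging over one gate $U$ is the orthogonal projection onto the span of the operators $P_c\otimes P_c$ \cite{CS06}. Define $J$ by
\[
\E\big[(U^\dagger)^{\otimes I}(P_a\otimes P_b)U^{\otimes I}\big]=\sum_cJ(a,b;c)\,P_c\otimes P_c.
\]
The Gram matrix of these operators is $(q^{-2d(c,\tau)})_{c,\tau}$. Inverting it by a Neumann series gives
\begin{equation}\label{chain}
J(a,b;c)=\sum_{r\ge0}(-1)^r\sum_{c=\tau_0\ne\tau_1\ne\dots\ne\tau_r}q^{-2\ell-d(\tau_r,a)-d(\tau_r,b)},\qquad\ell=\sum_{i=1}^rd(\tau_{i-1},\tau_i).
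\end{equation}

\begin{lem}\label{gate}
Write $e=d(a,c)+d(c,b)$.
\begin{enumerate}
\item $|J(a,b;c)|\le Cq^{-e}$. If $c\in[a,b]$, then $J(a,b;c)=q^{-e}(1+O(q^{-2}))$.
\item Suppose $I=I'\sqcup I''$, $a=a'h$ and $b=b'h$, with $a',b'\in\fS_{I'}$ and $h\in\fS_{I''}$. Then $J(a,b;c'h)=J(a',b';c')$ for $c'\in\fS_{I'}$, and $J(a,b;c)=0$ for all other $c$. In particular $J(a,a;c)=1_{\{c=a\}}$.
\item If $a,b,c\in H$, then $J(a,b;c)-\prod_jJ(a_j,b_j;c_j)=O(q^{-e-4})$. If also $c\in[a,b]$, this difference is $O(q^{-e-6})$.
\item If $a,b\in H$, $c\notin H$ and $e=d(a,b)+2$, then $J(a,b;c)=q^{-e}(1_{\{d(c,H)\ge2\}}+O(q^{-2}))$.
\end{enumerate}
\end{lem}

\begin{proof}
Call $2\ell+d(\tau_r,a)+d(\tau_r,b)$ the cost of a chain in \eqref{chain}. It is the total length of two paths, from $c$ to $a$ and from $c$ to $b$, that both follow the chain. So it is at least $e$, it has the parity of $e$, and it is at least $2\ell+d(a,b)$. There are at most $C^\ell$ chains of length $\ell$. This proves (1). Item (2) holds because $P_h\otimes P_h$ commutes with $U^{\otimes I''}$ and the $P_c\otimes P_c$ are linearly independent.

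For (3), the Gram matrix restricted to $H$ is a tensor product. Hence $\prod_jJ(a_j,b_j;c_j)$ is the sum \eqref{chain} over the chains inside $H$. By \eqref{convex}, a chain that leaves $H$ costs at least $e+4$. Now let $c\in[a,b]$, and consider such a chain of cost exactly $e+4$. If it ends outside $H$, then $\ell=1$, so it is $(c,\tau)$ for a neighbor $\tau\notin H$ of $c$. If it ends in $H$, then $\ell=2$, so it is $(c,\tau,c)$ for such a neighbor. By \eqref{nbr}, both chains have cost $e+4$ for every such $\tau$. Their signs are opposite, so they cancel.

For (4), a nontrivial chain of cost $e$ has $\ell=1$ and ends in $[a,b]\subset H$. There is no such chain if $d(c,H)\ge2$. If $d(c,H)=1$ there is exactly one, by \eqref{nbr}, and it cancels the trivial chain.
\end{proof}

\begin{defn}
A \emph{configuration} is a map $\sigma$ from sites to $\fS_I$ that equals $\mathrm{id}$ far to the left and $\gamma$ far to the right, and whose \emph{walls}, the cuts at which it changes, all have the same parity. We identify it with the operator $\bigotimes_iP_{\sigma(i)}$. Its length is $L(\sigma)=\sum_id(\sigma(i),\sigma(i+1))$, which is at least $L_0:=|\gamma|$. It is a \emph{ground} configuration if $L(\sigma)=L_0$, and it is then $H$-valued. For one replica, $\Gamma_x$ denotes the configuration whose only wall is at $x$. A configuration is \emph{sharp} if it is $H$-valued and each component is of the form $\Gamma_{x_j}$.
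\end{defn}

Conjugate $\sigma$ by the layer whose gates have the parity of its walls, and average. The result is a linear combination of configurations $\sigma'$ of the opposite parity. Such a $\sigma'$ takes a single value $c_x$ on the two sites of each gate $x$. We normalize the coefficients as
\[
\sT(\sigma,\sigma')=\frac{q^{L_0}}{\prod_j\lambda_{n_j,q}}\prod_xJ\big(\sigma(x-\tfrac12),\sigma(x+\tfrac12);c_x\big).
\]
The constants $\lambda_n>0$ and $\lambda_{n,q}=\lambda_n+O(q^{-2})$ will be chosen below. By Lemma \ref{gate}(2), gates without a wall do nothing. So changes spread at speed at most one, which we call the \emph{light cone property}.

Put $d(\sigma,\sigma')=\sum_id(\sigma(i),\sigma'(i))$. For configurations of opposite parity this is the length of the sequence that interlaces the values of $\sigma$ and $\sigma'$. It is therefore at least $\max(L(\sigma),L(\sigma'))$, and it has the parity of $L_0$. The row $\sigma$ of $\sT$ has at most $C^{L(\sigma)}$ nonzero entries, and $|\sT(\sigma,\sigma')|\le C^{L(\sigma)}q^{L_0-d(\sigma,\sigma')}$. Let $\|\cdot\|$ denote the supremum of the absolute row sums. It follows that for $r=1,2$,
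\begin{equation}\label{excited}
\text{the entries of $\sT$ with $d(\sigma,\sigma')\ge L_0+2r$ form a matrix of norm }O(q^{-2r}).
\end{equation}
Together with Lemma \ref{gate}(1), this gives
\begin{equation}\label{Tinf}
\|\sT-\sT_\infty\|\le Cq^{-2},\qquad\sT_\infty(\sigma,\sigma'):=\frac{1_{\{d(\sigma,\sigma')=L_0\}}}{\prod_j\lambda_{n_j}},
\end{equation}
where $\sigma,\sigma'$ again have opposite parity. The matrix $\sT_\infty$ connects only ground configurations, and it is a tensor product over the replicas. By \eqref{chain}, both matrices are invariant under the reflection $\sigma(i)\mapsto\sigma(-i)^{-1}\gamma$.

We first study $\sT_\infty$ for one replica of order $n$. Join two ground configurations of opposite parity when $d(\sigma,\sigma')=n-1$. A \emph{shape} is a ground configuration modulo translations, and $o$ is the shape of $\Gamma_0$. Let $\sA_n$ be the adjacency matrix of the resulting multigraph on shapes. It is symmetric and has bounded row sums, and $\sA_n(o,o)=2$. It is irreducible: moving the leftmost wall to the right and all other walls to the left leads from any shape to $o$. Define $\lambda_n$ to be the $\ell^2$ operator norm of $\sA_n$.

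In a ground configuration the rank $|\sigma(i)|$ increases from $0$ to $n-1$. The positions of its $n-1$ unit increments each move by $\pm1$ in one step, and they determine the configuration up to boundedly many choices. So only polynomially many configurations can be reached in $t$ steps. By Cauchy--Schwarz,
\begin{equation}\label{rows}
\|\sA_n^t\|\le C(1+t)^n\lambda_n^t.
\end{equation}

\begin{prop}[Binding]\label{gap}
The inequality \eqref{strict} holds. Moreover, $\lambda_n$ is a simple eigenvalue of $\sA_n$ with a positive eigenvector $\psi_n\in\ell^2$, and the rest of the spectrum lies in a compact subset of $(-\lambda_n,\lambda_n)$.
\end{prop}

We normalize $\psi_n(o)=1$ and put $\mu_n=\sum\psi_n^2$. Once $\psi_n$ is known, giving the step $\sigma\to\sigma'$ the probability $\psi_n(\sigma')/(\lambda_n\psi_n(\sigma))$ defines the \emph{Doob chain}. Its shape is reversible with respect to $\psi_n^2$, hence positive recurrent, and the mean return time to $o$ is $\mu_n$. The proof below uses a standard fact from the theory of nonnegative matrices \cite{VJ67}: adding a loop to a recurrent system strictly raises its growth rate.

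\begin{proof}
For $n=2$ there is one shape, and $\lambda_2=2$. Let $n\ge3$. Assume the spectral statement for all smaller orders, as well as the instances of \eqref{strict} that involve only smaller orders.

Let $n=n'+n''-1$ with $n',n''\ge2$. Run independent Doob chains of orders $n'$ and $n''$ from $\Gamma_0$. The pair of shapes is positive recurrent. At the successive times when both shapes equal $o$, the difference of the two positions is a random walk. Its steps are symmetric by reflection, and integrable by the light cone property, so it is recurrent. Hence the two chains are almost surely sharp at a common cut at some positive time. This means that
\begin{equation}\label{loops}
\sum(\lambda_{n'}\lambda_{n''})^{-\text{duration}}=1,
\end{equation}
where the sum is over pairs of paths stopped at the first such time.

Write $\gamma=(1\,2\cdots n)=\gamma'\gamma''$, with $\gamma'=(1\cdots n')$ and $\gamma''=(n'\cdots n)$. The map $(a',a'')\mapsto a'a''$ on $[\mathrm{id},\gamma']\times[\mathrm{id},\gamma'']$ is injective and does not increase distances. Since $|\gamma|=|\gamma'|+|\gamma''|$, it sends geodesics between the two extreme elements to geodesics from $\mathrm{id}$ to $\gamma$. It therefore sends the pairs of paths in \eqref{loops} injectively to paths of order $n$ stopped at their first return to $o$. The transposition $(1\,n)\in[\mathrm{id},\gamma]$ is not in the image. So the two-step path that inserts it at the wall and then removes it is an additional first-return path. The generating function of first-return paths thus exceeds $1$ at $1/(\lambda_{n'}\lambda_{n''})$, and also at some smaller $z$. Then $\sum_t\sA_n^t(o,o)z^t=\infty$, which gives $\lambda_n\ge1/z>\lambda_{n'}\lambda_{n''}$.

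Let $\lambda_*<\lambda_n$ be the largest of these products, and fix $t$. All but finitely many shapes have two consecutive walls at distance more than $2t$. Let $a$ be the value between them. For $t$ steps the two sides evolve independently, in $[\mathrm{id},a]$ and in $[a,\gamma]\cong[\mathrm{id},a^{-1}\gamma]$. Each side is a product of systems of smaller order, one for each cycle. By \eqref{rows} and the induction hypothesis, the number of $t$-step paths from such a shape is at most
\[
C(1+t)^C(\lambda_{|a|+1}\lambda_{n-|a|})^t\le C(1+t)^C\lambda_*^t.
\]
By symmetry and the Schur test, $\sA_n^t$ is a finite-rank operator plus an operator of $\ell^2$ norm at most $C(1+t)^C\lambda_*^t$. Letting $t\to\infty$ shows that the essential spectrum of $\sA_n$ lies in $[-\lambda_*,\lambda_*]$.

So $\sA_nf=\pm\lambda_nf$ has a nonzero real solution in $\ell^2$. For any solution, $|f|$ maximizes the quadratic form. It is thus an eigenvector for $\lambda_n$, and it is positive by irreducibility. Equality in $|\langle f,\sA_nf\rangle|\le\langle|f|,\sA_n|f|\rangle$ forces the product of the values of $f$ along each edge to have the sign $\pm$. The loop at $o$ excludes the minus sign. So every solution has constant sign, and the eigenvalue is simple.
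\end{proof}

For $k$ replicas, let $\psi(\sigma)$ be the product of the $\psi_{n_j}$ evaluated at the shapes of the components of $\sigma$. For a matrix $\mathsf M$ on configurations, let $\mathsf M'$ be obtained by setting the columns of sharp configurations to zero.

\begin{lem}\label{exc}
If $\|\mathsf M-\sT_\infty\|=O(q^{-2})$, then for large $q$ and all $m$,
\[
\|(\mathsf M')^m\|\le Ce^{-cm},\qquad\|(\mathsf M')^m-(\sT_\infty')^m\|\le Cq^{-2}e^{-cm}.
\]
Also, if $\sigma$ is a ground configuration, each of the following has total $\sT_\infty$-weight $\psi(\sigma)$:
\begin{enumerate}
\item the paths that start at $\sigma$ and stop at their first sharp configuration;
\item the paths that start at a given sharp configuration, are not sharp afterwards, and end with the same $k$ shapes as $\sigma$.
\end{enumerate}
Paths of length zero are allowed.
\end{lem}

\begin{proof}
On $k$-tuples of shapes, $\sT_\infty$ acts as $\bigotimes_j\sA_{n_j}/\lambda_{n_j}$. This self-adjoint operator fixes $\psi$ and has norm less than one on $\psi^\perp$. Since $\psi(o,\dots,o)>0$, its restriction to the functions vanishing at $(o,\dots,o)$ has $\ell^2$ norm less than one. The argument for \eqref{rows} gives $\|(\sT_\infty')^m\|\le Ce^{-cm}$. Choose $m_0$ for which this norm is at most $1/4$. Then $\|(\mathsf M')^{m_0}\|\le1/2$ for large $q$, which proves the first bound. The second follows by telescoping.

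In (1), the weight of a path is $\psi(\sigma)$ times its probability under the product of the Doob chains, whose shapes are recurrent. Item (2) follows from (1) because the $\sA_n$ are symmetric.
\end{proof}

We return to one replica and cut paths at their sharp times, as in Ornstein--Zernike theory \cite{CC86}. Let $G(t,x)=\sT^t(\Gamma_0,\Gamma_x)$. For $m\ge1$ let $K_q(m,x)=((\sT')^{m-1}\sT)(\Gamma_0,\Gamma_x)$, and define $K_\infty$ in the same way from $\sT_\infty$. These kernels are even in $x$ and are supported on $\{(m,x)\in\Lambda:|x|\le m\}$. The kernel $K_\infty$ is the law of the duration and displacement of an excursion of the Doob chain. By Lemma \ref{exc} it has exponential tails, and $\sum_x|K_q-K_\infty|(m,x)\le Cq^{-2}e^{-cm}$.

We can now choose $\lambda_{n,q}$. With the provisional value $\lambda_n$, the equation $\sum K_q(m,x)z^m=1$ has a simple real root $z=1+O(q^{-2})$. Set $\lambda_{n,q}=\lambda_n/z$, so that from now on $\sum K_q=1$. Put
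\[
\mu_{n,q}=\sum mK_q(m,x),\qquad D_{n,q}=\mu_{n,q}^{-1}\sum x^2K_q(m,x).
\]
Then $\mu_{n,q}\to\mu_n$, and $D_{n,q}$ has a limit $D_n$, which is positive because $K_\infty(1,\pm1)>0$.

Our upper bounds use the kernel $g_t(x)=\sqrt{1+t}/(1+t+x^2)$. It satisfies $\sum_xg_t(x)\le C$ and $g_t\le(1+t)^{-1/2}$. It also satisfies the ``3P inequality'' (compare \cite{BJ07})
\begin{equation}\label{3P}
g_s(w)g_t(x-w)\le Cg_{s+t}(x)\big(g_s(w)+g_t(x-w)\big).
\end{equation}
Indeed, the smaller factor on the left is at most $C(1+s+t)^{-1/2}$ and also at most $4\sqrt{1+s+t}/x^2$. Summing \eqref{3P} over $w$ gives $g_s*g_t\le Cg_{s+t}$.

\begin{lem}\label{llt}
Uniformly in large $q$ and in $(t,x)\in\Lambda$ with $t\ge1$,
\[
|G(t,x)|\le Cg_t(x),\quad G(t,x)=\frac2{\mu_{n,q}}p_{D_{n,q}t}(x)+O(t^{-1}),\quad\sum_xG(t,x)=\frac1{\mu_{n,q}}+O(e^{-ct}).
\]
\end{lem}

\begin{proof}
Let $\hat G_t(\theta)=\sum_xG(t,x)e^{i\theta x}$ and $\hat K_q(z,\theta)=\sum K_q(m,x)z^me^{i\theta x}$. Then $\sum_tz^t\hat G_t=(1-\hat K_q)^{-1}$. On a complex neighborhood of $\{|z|\le1\}\times[-\frac\pi2,\frac\pi2]$, the functions $\hat K_q$ are analytic and converge uniformly to $\hat K_\infty$. Since $K_\infty(1,\pm1)>0$, the only zero of $1-\hat K_\infty$ in this compact set is $(1,0)$, and it is simple in $z$.

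Apply Rouch\'e's theorem and the residue theorem on a circle of radius slightly larger than one. For complex $\theta$ near $0$ we obtain
\[
\hat G_t(\theta)=\big(\mu_{n,q}^{-1}+O(|\theta|^2)\big)\exp\big(-\tfrac12D_{n,q}t\theta^2+O(t|\theta|^4)\big)+O(e^{-ct}).
\]
On a complex neighborhood of the rest of $[-\frac\pi2,\frac\pi2]$ we obtain $\hat G_t=O(e^{-ct})$. Taking $\theta=0$ gives the third claim. The second follows from
\[
G(t,x)=\frac1\pi\int_{-\pi/2}^{\pi/2}\hat G_t(\theta)e^{-i\theta x}d\theta.
\]
The integrand is $\pi$-periodic, so we may shift the contour by $\pm ic/\sqrt{1+t}$. This gives $|G(t,x)|\le C(1+t)^{-1/2}e^{-c|x|/\sqrt{1+t}}$, which implies the first claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bind}]
Put $O_{s,t}=(\mathbf U_{s,t}^\dagger)^{\otimes n}\Gamma_y\mathbf U_{s,t}^{\otimes n}$. Writing $\tr\rho^n$ as the expectation of a cyclic shift gives
\begin{equation}\label{swap}
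R_n(t,y)=\langle0\cdots0|O_{0,t}|0\cdots0\rangle,\qquad R_n(s,x;t,y)=\overline{\tr}\,(O_{s,t}\Gamma_x^{-1}),
\end{equation}
where $\overline\tr$ is the normalized trace. Average the layers one at a time. Using translation and reflection invariance, we get
\begin{align*}
F(t)&:=\omega_{n,q}^{-t}\,\E R_n(t,y)=\sum_\sigma\sT^t(\Gamma_0,\sigma),\\
F(t,y)&:=\omega_{n,q}^{-t}\,\E R_n(0,0;t,y)=\sum_\sigma\sT^t(\Gamma_0,\sigma)\,q^{-d(\sigma,\Gamma_y)}.
\end{align*}
Cut each path at its last sharp time. By Lemmas \ref{exc} and \ref{llt}, $F(t)=A_{n,q}+O(e^{-ct})$, where
\[
A_{n,q}=\mu_{n,q}^{-1}\sum_{m\ge0}\sum_\sigma(\sT')^m(\Gamma_0,\sigma)\longrightarrow\mu_n^{-1}\sum\psi_n\in(0,\infty).
\]
Likewise $F(t,y)=\sum_{m,x}G(t-m,y-x)h(m,x)$, with $h(m,x)=\sum_\sigma(\sT')^m(\Gamma_0,\sigma)q^{-d(\sigma,\Gamma_x)}$. Unless $m=x=0$, every $\sigma$ that contributes has $d(\sigma,\Gamma_x)\ge\max(1,|x|-m)$. Therefore
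\[
|h(m,x)-1_{\{m=x=0\}}|\le Cq^{-1}e^{-c(m+|x|)}.
\]
Lemma \ref{llt} now gives the stated expansion, with $B_{n,q}=2\mu_{n,q}^{-1}\sum h\to2/\mu_n$. It also gives the bound $|F(t,y)|\le Cg_t(y)$, which we use below. The inequality \eqref{strict} is part of Proposition \ref{gap}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s4}

Fix $a_1,\dots,a_k\in\mathcal A$, and attach one replica to each. Constants may now depend on these indices. By \eqref{swap} the walls travel from the output of the circuit to its input, so we reverse the direction of time. The right side of \eqref{dyson} keeps its form under this reversal.

After relabeling, replica $j$ is \emph{born} at $(s_j,x_j)\in\Lambda$ and \emph{dies} at a time $t_j$, with $t_j-s_j$ of order $\e^{-2}$. A replica that belongs to an operator entropy is \emph{pinned}, and dies at a given point $(t_j,y_j)\in\Lambda$. A replica that belongs to a state entropy is \emph{free}, and dies at the last time $t_*=\max_jt_j$. We call the $s_j$ and $t_j$ \emph{event times}. Replica $j$ is \emph{alive} at time $u$ if $s_j\le u<t_j$.

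The state at time $u$ is a configuration of the replicas that are alive. One step consists of the matrix $\sT$ for those replicas, followed by the deaths and then the births at the new time. These are defined as follows.
\begin{itemize}
\item A birth tensors the configuration with $\Gamma_{x_j}$.
\item A pinned death multiplies by $\Gamma_{y_j}^{-1}$ and takes the normalized partial trace over $I_j$.
\item After the pinned deaths at time $t_*$, the remaining replicas are evaluated in the state $|0\cdots0\rangle$. This gives $1$ for every configuration.
\end{itemize}
The normalized partial trace of $P_a$ over $I_j$ is $q^{z-n_j}P_{a'}$. Here $a'$ is obtained by deleting $I_j$ from the cycles of $a$, and $z\le n_j$ counts the cycles contained in $I_j$. So each event sends a configuration to a single configuration, with a weight in $[0,1]$. On $H$-valued configurations it acts on each replica separately.

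We compare this with the \emph{independent model}. It has the same events, but $\sT$ is replaced by the tensor product $\sT^0$ of the one-replica matrices, extended by zero outside the $H$-valued configurations. By \eqref{Tinf}, Lemma \ref{exc} applies to both $\sT$ and $\sT^0$.

A \emph{node} $\bz=(u,\vec w)$ consists of a time $u$ and the wall positions of a sharp configuration of the replicas alive at time $u$. The empty configuration counts as sharp. Let $\bz_-$ and $\bz_+$ be the empty nodes at times $\min_js_j-1$ and $t_*$. Let $\mathcal K(\bz,\bz')$ be the total weight of the paths from $\bz$ to a later node $\bz'$ that are not sharp in between. Define $\mathcal K^0$ likewise for the independent model, and put
\[
\cG^0=\sum_{r\ge0}(\mathcal K^0)^r,\qquad\cV=\mathcal K-\mathcal K^0.
\]

\begin{prop}[Moment formula]\label{formula}
Let $R^{(j)}$ be the quantity $R_{n_j}$ attached to replica $j$. Then
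\begin{equation}\label{series}
\E\prod_{j=1}^k\omega_{n_j,q}^{-(t_j-s_j)}R^{(j)}=\sum_{r\ge0}\big(\cG^0(\cV\cG^0)^r\big)(\bz_-,\bz_+).
\end{equation}
The kernel $\cG^0(\bz,\bz')$ is a product over the replicas. The factor is $G$ for a replica alive at $\bz'$, it is $F$ for one that dies on the way, and it is $1$ otherwise.
\end{prop}

\begin{proof}
Take the tensor product of the formulas \eqref{swap}, and average the independent layers in turn. This shows that the left side is the total weight of all paths from $\bz_-$ to $\bz_+$. Cutting at the sharp times gives $\sum_r\mathcal K^r(\bz_-,\bz_+)$. Now substitute $\mathcal K=\mathcal K^0+\cV$ and regroup; all sums are finite. Finally, $\cG^0$ is the total weight of all paths in the independent model, so it factorizes.
\end{proof}

For a node $\bz=(u,\vec w)$, let $z_j$ be $(s_j,x_j)$, $(u,w_j)$ or $(t_j,y_j)$, according as replica $j$ is unborn, alive or dead. Write $g(t,x)=g_t(x)$, and set $\bg(\bz,\bz')=\prod_jg(z_j'-z_j)$. When $\bz'=\bz_+$, the factors of the free replicas are omitted. By Section \ref{s3}, for any intermediate time $u'$,
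\begin{equation}\label{major}
|\cG^0|\le C\bg,\qquad\sum_{\bz'\text{ at time }u'}\bg(\bz,\bz')\bg(\bz',\bz'')\le C\bg(\bz,\bz'').
\end{equation}

The leading part of $\cV$ comes from the following two-step process. For two replicas of order two it is the process that couples replicas in \cite{ZN19}.

\begin{defn}
Take two replicas of orders $m$ and $n$. An \emph{exchange} is a triple $(\sigma,\sigma'',\sigma')$ of configurations with these properties: $\sigma$ and $\sigma'$ are ground configurations with even walls, $\sigma''$ has odd walls,
\[
d(\sigma,\sigma'')=d(\sigma'',\sigma')=L_0+2,
\]
and the value $c$ of $\sigma''$ at the sites $\pm\frac12$ satisfies $d(c,H)\ge2$. By \eqref{convex}, all other values of $\sigma''$ lie in $H$. Define
\begin{equation}\label{kappa}
\kappa_{mn}=\frac{2}{\mu_m\mu_n\lambda_m^2\lambda_n^2}\sum_{\text{exchanges}}\psi(\sigma)\psi(\sigma').
\end{equation}
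\end{defn}

\begin{lem}\label{vertex}
Let $\bz=(u,\vec w)$ and $\bz'=(u+m,\vec w')$, with $m\ge1$.
\begin{enumerate}
\item $|\cV(\bz,\bz')|\le Cq^{-2}e^{-cm}\bg(\bz,\bz')$.
\item Suppose that $(u,u+m]$ contains no event time. Then $|\cV(\bz,\bz')|\le C\e e^{-cm}\bg(\bz,\bz')$. Moreover, $\cV(\bz,\bz')=0$ unless $|w_l'-w_l|\le2km$ for all $l$, and $|w_i-w_j|\le2m$ for some pair $i\ne j$.
\item Suppose in addition that no pair other than $\{i,j\}$ is within distance $2m$. Then $\cV(\bz,\bz')=\e\cV^{ij}+O(q^{-6})$. For a given set of living replicas, $\cV^{ij}$ is a nonnegative function of $(m,w_i-w_j,\vec w'-\vec w)$ that does not depend on $q$. Its sum over these variables is
\begin{equation}\label{mass}
\tfrac12\,\kappa_{n_in_j}\prod_{l\ \mathrm{alive}}\mu_{n_l}<\infty.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Call the spatial coordinates of the points $z_j$ the seeds. At most $2km$ sites lie within distance $m$ of a seed. By the light cone property, at every other site the configuration agrees, for $m$ steps, with the sharp configuration that has each living replica at its seed. So a replica that is alive at $\bz'$ has moved by at most $2km$. If a pinned replica dies at distance $x$ from its seed, then each of these other sites lying between the two points contributes a factor at most $q^{-1}$. The death thus has weight at most $q^{-(x-2km)_+}$.

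Both $\mathcal K$ and $\mathcal K^0$ are products of $m$ steps, at most $2k$ of which contain events. Telescope their difference, using $\|\sT-\sT^0\|\le Cq^{-2}$, and apply Lemma \ref{exc} between events. This bounds $|\cV|$ by $Cq^{-2}e^{-cm}$ times the above bounds on the death weights. Since $1/g_l(x)\le1+m+x^2$ for $l\le m$, we obtain (1) after decreasing $c$.

Now suppose there are no events. If all pairs are more than $2m$ apart, no gate carries walls of two replicas. Then $\cV=0$ by Lemma \ref{gate}(2). In general, let $\Pi$ be the projection onto the $H$-valued configurations, and write
\[
\sT=\sT^0+\Delta+\sX,\qquad\Delta=\Pi\sT\Pi-\sT^0,\qquad\sX=\sT-\Pi\sT\Pi.
\]
By \eqref{excited}, $\|\sX\|\le Cq^{-2}$. We also have $\|\Delta\|\le Cq^{-6}$. To see this, telescope over the gates and apply Lemma \ref{gate}(3). The entries with $d(\sigma,\sigma')=L_0$ gain a factor $q^{-6}$. The others gain a factor $q^{-4}$ over the bound that gave \eqref{excited}.

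Expand $\mathcal K$ according to this decomposition. The term containing only $\sT^0$ is $\mathcal K^0$. By Lemma \ref{exc}, a term with $r_1$ factors $\Delta$ and $r_2$ factors $\sX$ has norm at most $Ce^{-cm}(Cq^{-6})^{r_1}(Cq^{-2})^{r_2}$. Hence the terms with $r_1\ge1$ or $r_2\ge3$ add up to $O(q^{-6}e^{-cm/2})$.

Consider the remaining terms. Both endpoints are $H$-valued, and $\Pi\sX\Pi=0$. So a term vanishes unless it has exactly two factors $\sX$ and they are adjacent. These terms add up to $O(\e e^{-cm/2})$, which proves (2). With a further error $O(q^{-6})$, we may replace $\sT^0$ by $\sT_\infty$ in them. The two factors $\sX$ then form a double step $\sigma\to\sigma''\to\sigma'$ between ground configurations, where $\sigma''$ is not $H$-valued.

In the setting of (3), Lemma \ref{gate}(2) shows that the replicas other than $i$ and $j$ factor out of the double step. Up to the same error, they make two steps of $\sT_\infty$. For the pair $\{i,j\}$, \eqref{excited} lets us keep only the double steps with $d(\sigma,\sigma'')=d(\sigma'',\sigma')=L_0+2$. In the first step, exactly one gate has $c\notin[a,b]$. This value lies outside $H$, so Lemma \ref{gate}(4) applies to it. In the second step $d(\sigma'',\sigma')=L(\sigma'')$, so every gate has $c\in[a,b]$. Up to $O(q^{-6})$, the double step of the pair thus has weight $\e\lambda_{n_i}^{-2}\lambda_{n_j}^{-2}$ if it is a translate of an exchange, and weight zero otherwise. This defines $\cV^{ij}$.

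It remains to sum $\cV^{ij}$. Summing over $w_i-w_j$ is the same as summing over the relative position of the pair just before the double step. By Lemma \ref{exc}, the parts of the path before and after the double step then contribute $\psi(\sigma)$ and $\psi(\sigma')$. Each replica $l\ne i,j$ gives the factor $\langle\psi_{n_l},(\sA_{n_l}/\lambda_{n_l})^2\psi_{n_l}\rangle=\mu_{n_l}$. The pair gives $\frac12\kappa_{n_in_j}\mu_{n_i}\mu_{n_j}$. This is \eqref{mass}. It is finite by (2), applied to two replicas.
\end{proof}

To show that $\kappa$ is positive definite, we cut each exchange into two halves. A similar decomposition of annular permutations is used in \cite{KMS07} to diagonalize the fluctuations of Wishart matrices.

\begin{lem}\label{pd}
For every $N$, the matrix $(\kappa_{mn})_{2\le m,n\le N}$ is positive definite.
\end{lem}

\begin{proof}
A \emph{half} of size $r\ge1$ on an $n$-element set is an injective partial map $f$ of the set to itself whose domain omits $r$ points. Let $\mathrm{Out}$ be the set of these points, and let $\mathrm{In}$ be the complement of the range. For a permutation $h$, let $z(h,f)$ count the cycles of the partial map $h^{-1}f$, and put
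\[
d(h,f)=n-z(h,f)-r/2.
\]
Start at a point of $\mathrm{In}$, and apply $h^{-1},f,h^{-1},f,\dots$ until $h^{-1}$ lands in $\mathrm{Out}$. This defines a bijection $\pi(h,f):\mathrm{In}\to\mathrm{Out}$. Reversing all arrows shows that
\begin{equation}\label{dual}
d(h^{-1},f^{-1})=d(h,f),\qquad\pi(h^{-1},f^{-1})=\pi(h,f)^{-1}.
\end{equation}

A permutation $c\notin H$ of $I_1\sqcup I_2$ consists of two halves $f_1,f_2$ of a common size $r$, together with bijections $\alpha:\mathrm{Out}_1\to\mathrm{In}_2$ and $\beta:\mathrm{Out}_2\to\mathrm{In}_1$. It has a neighbor in $H$ exactly when $r=1$. Let $h=(h_1,h_2)\in H$. The cycles of $h^{-1}c$ that meet both replicas correspond to the cycles of $\beta\,\pi(h_2,f_2)\,\alpha\,\pi(h_1,f_1)$, which is a permutation of the $r$ points of $\mathrm{In}_1$. Therefore
\begin{equation}\label{glue}
d(h,c)=d(h_1,f_1)+d(h_2,f_2)+\big|\beta\,\pi(h_2,f_2)\,\alpha\,\pi(h_1,f_1)\big|.
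\end{equation}
In particular, glue $f$ to a copy of $f^{-1}$ by the identity maps. By \eqref{dual}, the resulting $c$ satisfies $d((h,h^{-1}),c)=2d(h,f)$ for all $h$. Then \eqref{convex} gives
\begin{equation}\label{halfineq}
d(a,f)+d(b,f)\ge d(a,b)+1
\end{equation}
for all permutations $a,b$ of the $n$-element set.

Consider triples $(\sigma,\sigma'',\sigma')$ for one replica of order $n$, with $\sigma,\sigma'$ ground configurations with even walls. Here $\sigma''$ has odd walls, and its value at the sites $\pm\frac12$ is replaced by a half $f$ of size at least two. By \eqref{halfineq}, $d(\sigma,\sigma'')\ge n$ and $d(\sigma',\sigma'')\ge n$. Call the triple a \emph{half-exchange} if both are equalities. Its \emph{type} $\ft$ is the isomorphism class of the pair of sets $(\mathrm{In},\mathrm{Out})$ with the four bijections $\pi(h,f)$, for $h=\sigma(\pm\frac12),\sigma'(\pm\frac12)$. The dual type $\ft^*$ is obtained by swapping the two sets and inverting the bijections. Let $W_n(\ft)$ be the sum of $\psi_n(\sigma)\psi_n(\sigma')$ over the half-exchanges of type $\ft$.

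For two replicas of orders $m$ and $n$ we have $L_0+2=m+n$. By \eqref{glue}, an exchange is therefore a pair of half-exchanges, together with $(\alpha,\beta)$ for which the last term of \eqref{glue} vanishes at all four values of $h$. This condition says that $(\beta^{-1},\alpha)$ is an isomorphism from the first structure to the dual of the second. So the sum in \eqref{kappa} equals $\sum_\ft|\mathrm{Aut}\,\ft|\,W_m(\ft)W_n(\ft^*)$.

Now apply inversion, followed by a conjugation that takes $\gamma^{-1}$ to $\gamma$. This is an isometry fixing $\mathrm{id}$ and $\gamma$, so it preserves $\psi_n$. By \eqref{dual} it sends half-exchanges of type $\ft$ to half-exchanges of type $\ft^*$. Hence $W_n(\ft^*)=W_n(\ft)$, and
\begin{equation}\label{gram}
\kappa_{mn}=2\sum_\ft|\mathrm{Aut}\,\ft|\,\frac{W_m(\ft)}{\mu_m\lambda_m^2}\,\frac{W_n(\ft)}{\mu_n\lambda_n^2}.
\end{equation}
This is a Gram matrix. Take $\sigma=\sigma'=\Gamma_0$, let $f$ be the empty map, and let $\sigma''$ agree with $\Gamma_0$ elsewhere. This is a half-exchange whose type $\ft_n$ has size $n$. Thus $W_n(\ft_n)>0$, while $W_m(\ft_n)=0$ for $m<n$. So the vectors $W_2,\dots,W_N$ are linearly independent.
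\end{proof}

\begin{prop}[Limit of the moments]\label{lim}
As $q\to\infty$, $\E[Z^q_{a_1}\cdots Z^q_{a_k}]\to\E[\cZ_{a_1}\cdots\cZ_{a_k}]$.
\end{prop}

\begin{proof}
Let $k'$ be the number of pinned replicas. We must divide \eqref{series} by $\e^{k'}$ and by the constants $A_{n_j,q}$ or $B_{n_j,q}$. Note that $\bg(\bz_-,\bz_+)\le C\e^{k'}$. We first bound the terms of \eqref{series}, and then find their limits. We call each factor $\cV$ a vertex.

By Lemma \ref{vertex} and \eqref{major}, $(|\cV|\,|\cG^0|)(\bz,\bz'')\le Cv(\bz)\bg(\bz,\bz'')$, where
\[
v(u,\vec w)=\e\sum_{i<j\text{ alive}}e^{-c|w_i-w_j|}+q^{-2}\sum_\tau e^{-c|u-\tau|}
\]
and $\tau$ runs over the event times. The second sum accounts for the vertices that contain an event. Let $\bz_1,\dots,\bz_r$ be the initial nodes of the vertices, at times $u_1<\dots<u_r$, and put $u_{r+1}=t_*$.

We sum over the positions in $\bz_1$, then over those in $\bz_2$, and so on. For a term $e^{-c|w_i-w_j|}$, we apply \eqref{3P} and $g_t\le(1+t)^{-1/2}$ to replica $i$, and then sum the exponential over $w_i$. (If replica $i$ is free and the next node is $\bz_+$, the bound on $g_t$ is enough.) We sum over the other positions as in \eqref{major}. This bounds the $r$th term of \eqref{series} by
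\begin{equation}\label{bound}
C^{r+1}\e^{k'}\sum_{u_1<\dots<u_r}\prod_{l=1}^r\bigg[\frac{\e}{\sqrt{1+u_{l+1}-u_l}}+\sum_\tau\frac{\e}{\sqrt{1+|u_l-\tau|}}+q^{-2}\sum_\tau e^{-c|u_l-\tau|}\bigg].
\end{equation}
All times lie in an interval of length $O(\e^{-2})$. So for fixed $\vartheta\ge1$ we may insert $e^{-\vartheta\e^2(u_{l+1}-u_l)}$ in the $l$th factor, at a total cost $e^{C\vartheta}$. The sum of that factor over $u_l$ is then at most $C(\vartheta^{-1/2}+q^{-2})$, uniformly in $u_{l+1}$. Sum over $u_1,u_2,\dots$ in turn, and take $\vartheta$ large. For large $q$, this bounds \eqref{bound} by $C2^{-r}\e^{k'}$. It is therefore enough to find the limit for each fixed $r$.

Fix $\delta>0$ and $M<\infty$. The same bounds show that, after division by $\e^{k'}$, the following parts of the $r$th term are small.
\begin{itemize}
\item The part in which some vertex contains an event is $O(q^{-2})$.
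\item The part in which some vertex lasts longer than $M$ is $O(e^{-cM})$.
\item Among the rest, the part in which some $u_l$ is within $\delta\e^{-2}$ of an event time or of $u_{l+1}$ is $O(\delta^{1/2})$.
\end{itemize}
In what remains, every factor $G$ or $F$ has duration at least $\delta\e^{-2}/2$, provided $\delta$ is small. The factors $F$ of the free replicas equal $A_{n,q}+o(1)$. Every other factor is at most $C_\delta\,\e/(1+\e^2x^2)$, where $x$ is its displacement. By Lemma \ref{llt} and Theorem \ref{bind}, uniformly in $x$,
\[
G(t,x)=\frac{2\e}{\mu_n}p_{D_n\e^2t}(\e x)+o(\e),\qquad F(t,x)=\e B_{n,q}\,p_{D_n\e^2t}(\e x)+o(\e).
\]

Consider a vertex at which $b$ replicas are alive. It adds $b$ factors $G$, each of order $\e$, and it is itself of order $\e$. Its time ranges over order $\e^{-2}$ values. Since some pair is within distance $2M$, only $b-1$ positions range on the scale $\e^{-1}$. The powers of $\e$ cancel, so we have a Riemann sum. The bound $C_\delta\,\e/(1+\e^2x^2)$ on the kernel entering each of these $b-1$ positions gives an integrable majorant. If two different pairs are within distance $2M$, one more position is constrained, and the contribution is $O(\e)$. We may thus replace each vertex by $\e\sum_{i<j}\cV^{ij}$, using Lemma \ref{vertex}(3), and pass to the limit.

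At a given time the positions lie on a lattice of spacing two. So, as $M\to\infty$, the constant attached to a vertex of the pair $\{i,j\}$ tends by \eqref{mass} to
\[
2^{-(b-1)}\cdot\prod_{l\text{ alive}}\frac2{\mu_{n_l}}\cdot\frac12\,\kappa_{n_in_j}\prod_{l\text{ alive}}\mu_{n_l}=\kappa_{n_in_j}.
\]
The positions of the other replicas integrate out by the semigroup property of $p$. The constant in the last factor $F$ of each replica cancels its normalization. Letting $q\to\infty$, then $M\to\infty$, then $\delta\to0$, we obtain the $r$th term of \eqref{dyson}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{pd} the matrices $(\kappa_{mn})_{2\le m,n\le N}$ are positive definite, so noises with this covariance exist. Proposition \ref{lim} gives the convergence of all mixed moments. Proposition \ref{crit} then gives the convergence in law.
\end{proof}

\begin{rk}\label{values}
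For $n=2$ we have $\lambda_2=2$, $\mu_2=D_2=1$ and $W_2(\ft_2)=1$. For $n=3$, a shape other than $o$ has two walls at distance $2l$, $l\ge1$, with one of three transpositions between them. The eigenvector is $\psi_3=2^{-l/2}$, so $\lambda_3=2+3/\sqrt2$ and $\mu_3=4$. Under the Doob chain the midpoint of the two walls moves by $\pm1$ with probability $1/\lambda_3$ each, and otherwise stays fixed. Hence $D_3=2/\lambda_3$.

Six halves of size two occur in half-exchanges of order three, namely $i\mapsto i$ and $i\mapsto\gamma(i)$ for $i=1,2,3$. All these half-exchanges have type $\ft_2$, and each half contributes $\sum_{l\ge0}(2^{-l/2}+2^{-(l+1)/2})^2=3+2\sqrt2$. Thus $W_3(\ft_2)=6(3+2\sqrt2)$, while $W_3(\ft_3)=1$. Since $|\mathrm{Aut}\,\ft_n|=n$, formula \eqref{gram} gives the values stated in the introduction.
\end{rk}

\begin{thebibliography}{NRVH17}
\bibitem[ACQ11]{ACQ11} G. Amir, I. Corwin, and J. Quastel. Probability distribution of the free energy of the continuum directed random polymer in $1+1$ dimensions. \emph{Comm. Pure Appl. Math.} 64, 2011.
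\bibitem[Bia97]{Bia97} P. Biane. Some properties of crossings and partitions. \emph{Discrete Math.} 175, 1997.
\bibitem[BJ07]{BJ07} K. Bogdan and T. Jakubowski. Estimates of heat kernel of fractional Laplacian perturbed by gradient operators. \emph{Comm. Math. Phys.} 271, 2007.
\bibitem[CC86]{CC86} J. T. Chayes and L. Chayes. Ornstein--Zernike behavior for self-avoiding walks at all noncritical temperatures. \emph{Comm. Math. Phys.} 105, 1986.
\bibitem[C\'S06]{CS06} B. Collins and P. \'Sniady. Integration with respect to the Haar measure on unitary, orthogonal and symplectic group. \emph{Comm. Math. Phys.} 264, 2006.
\bibitem[Jan97]{Jan97} S. Janson. \emph{Gaussian Hilbert Spaces}. Cambridge University Press, 1997.
\bibitem[JHN18]{JHN18} C. Jonay, D. A. Huse, and A. Nahum. Coarse-grained dynamics of operator and state entanglement. arXiv:1803.00089, 2018.
\bibitem[KMS07]{KMS07} T. Kusalik, J. A. Mingo, and R. Speicher. Orthogonal polynomials and fluctuations of random matrices. \emph{J. Reine Angew. Math.} 604, 2007.
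\bibitem[KRPS18]{KRPS18} C. W. von Keyserlingk, T. Rakovszky, F. Pollmann, and S. L. Sondhi. Operator hydrodynamics, OTOCs, and entanglement growth in systems without conservation laws. \emph{Phys. Rev. X} 8, 021013, 2018.
\bibitem[MF14]{MF14} G. R. Moreno Flores. On the (strict) positivity of solutions of the stochastic heat equation. \emph{Ann. Probab.} 42, 2014.
\bibitem[Mue91]{Mue91} C. Mueller. On the support of solutions to the heat equation with noise. \emph{Stochastics Stochastics Rep.} 37, 1991.
\bibitem[NRVH17]{NRVH17} A. Nahum, J. Ruhman, S. Vijay, and J. Haah. Quantum entanglement growth under random unitary dynamics. \emph{Phys. Rev. X} 7, 031016, 2017.
\bibitem[NVH18]{NVH18} A. Nahum, S. Vijay, and J. Haah. Operator spreading in random unitary circuits. \emph{Phys. Rev. X} 8, 021014, 2018.
\bibitem[Par24]{Par24} S. Parekh. Moment-based approach for two erratic KPZ scaling limits. arXiv preprint, November 2024.
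\bibitem[Par25]{Par25} S. Parekh. Intermediate disorder for directed polymers with space-time correlations. arXiv:2503.17888, 2025.
\bibitem[Tsa24]{Ts24} L.-C. Tsai. Stochastic heat flow by moments. arXiv:2410.14657, 2024.
\bibitem[VJ67]{VJ67} D. Vere-Jones. Ergodic properties of nonnegative matrices I. \emph{Pacific J. Math.} 22, 1967.
\bibitem[VM24]{VM24} S. Vardhan and S. Moudgalya. Entanglement dynamics from universal low-lying modes. arXiv:2407.16763, 2024.
\bibitem[Wal86]{Wal86} J. B. Walsh. An introduction to stochastic partial differential equations. Lecture Notes in Math. 1180, Springer, 1986.
\bibitem[ZN19]{ZN19} T. Zhou and A. Nahum. Emergent statistical mechanics of entanglement in random unitary circuits. \emph{Phys. Rev. B} 99, 174205, 2019.
\end{thebibliography}

\end{document}
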